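\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pin}{P^{\mathrm{in}}}
\newcommand{\Pout}{P^{\mathrm{out}}}
\newcommand{\Lin}{L^{\mathrm{in}}}
\newcommand{\Lout}{L^{\mathrm{out}}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[Pseudo-Anosov flows from gluing building blocks]{Pseudo-Anosov flows in dimension 3 from gluing building blocks with boundary of any genus}
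\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a gluing theorem for pseudo-Anosov flows. A building block is a compact 3-manifold with a flow whose maximal invariant set is hyperbolic, and whose boundary is transverse to the flow off finitely many periodic orbits. We allow singular orbits, boundary of any genus, and boundary laminations which are not filling. When the entrance lamination and the image of the exit lamination bind the boundary, we show that a compactly supported isotopy of the gluing map produces a pseudo-Anosov flow if and only if there is no bigon and no Reeb region. For an arbitrary gluing map we give a necessary and sufficient condition on a finite iterate of the return map. The flow on the block is not modified. This extends the gluing theorems of B\'eguin--Bonatti--Yu and of Paulet for Anosov flows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
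\tableofcontents

\section*{Introduction}

A pseudo-Anosov flow can be cut along a surface which is transverse to it, or transverse off finitely many periodic orbits. Examples are the tori of the modified JSJ decomposition of Barbot and Fenley \cite{BF}, and closed transverse surfaces of higher genus. This paper is about the opposite operation. Given pieces of flows and a map matching their boundaries, we ask when the pieces can be assembled into a pseudo-Anosov flow.

\subsection*{Previous gluing theorems}
For Anosov flows, the examples of Franks--Williams \cite{FW} and Bonatti--Langevin \cite{BL} have grown into a general theory.
\begin{itemize}
\item B\'eguin, Bonatti and Yu \cite{BBY} treat blocks with transverse boundary and without attractors or repellers. Their boundary laminations are \emph{filling}, meaning that all complementary regions are strips. Their gluing map is \emph{strongly transverse}, meaning that the two laminations cut the boundary into rectangles. They obtain an Anosov flow after deforming the block and the gluing map.
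\item Paulet \cite{Pau} proves the same for \emph{quasi-transverse} boundary, which may contain periodic orbits, and allows attractors and repellers. The filling hypothesis is kept.
\item Hozoori \cite{Ho} shows that, for smooth oriented blocks with transverse boundary and filling laminations, only the gluing map needs to be deformed. Pinsky and Salmoiraghi \cite{PS} glue a class of bicontact blocks along quasi-transverse tori.
\end{itemize}
In all these results the boundary has Euler characteristic zero and there are no singular orbits. For pseudo-Anosov flows, Barbot and Fenley \cite{BF} glue explicit Seifert fibered blocks along tori. Barthelm\'e and Paulet \cite{BP} determine when two gluings along tori, already known to be transitive pseudo-Anosov, are orbit equivalent. The Gabai--Mosher construction \cite{Mo} (see also \cite{LT}) involves surfaces of higher genus, but its input is a finite depth foliation rather than a prescribed block. We know of no general existence theorem for pseudo-Anosov gluings.

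\subsection*{The Gluing Theorem}
Precise definitions are in Section~\ref{sec:prelim}. A \emph{building block} $(P,X)$ is a compact 3-manifold with a flow whose maximal invariant set $\Lambda$ is hyperbolic. The boundary consists of an entrance part $\Pin$, an exit part $\Pout$, and finitely many periodic orbits. There may be singular orbits, in the interior or on the boundary. Near the singular orbits and the boundary orbits the flow is assumed to be linear. A \emph{gluing map} is a diffeomorphism $\varphi\colon\Pout\to\Pin$ which respects the linear models. We do not assume that $P$ is connected or orientable.

The surface $S=\Pin$ carries two laminations: the trace $L^s$ of $W^s(\Lambda)$, and the image $L^u$ under $\varphi$ of the trace of $W^u(\Lambda)$ on $\Pout$. The return map of the glued flow is a diffeomorphism
\[
\theta\colon S\ssm L^s\longrightarrow S\ssm L^u .
\]
Two laminations \emph{bind} $S$ if they are transverse, every half-leaf of each meets the other, and every complementary region of their union is a polygon, with any number of sides. A binding pair with no two-sided region (\emph{bigon}) is a \emph{grid}. A component $R$ of $S\ssm L^s$ is a \emph{Reeb region} if it is a M\"obius band bounded by a closed leaf, or an annulus bounded by closed leaves in which the preimage of an arc crossing $\theta(R)$ spirals onto both boundary circles in the same direction. This notion depends only on the block.

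An \emph{adjustment} of $\varphi$ is obtained by an isotopy whose support is a compact subset of $\Pout$ disjoint from $W^u(\Lambda)$. It changes neither the block, nor the topology of the glued manifold, nor $L^s$ and $L^u$.

\begin{thmintro}[Gluing Theorem]\label{thm:A}
Let $(P,X)$ be a building block and $\varphi$ a gluing map such that $L^s$ and $L^u$ bind $S$. The following are equivalent.
\begin{enumerate}
\item There is no bigon and no Reeb region.
\item For some adjustment $\varphi'$ of $\varphi$, the flow induced on $P/\varphi'$ is pseudo-Anosov.
\end{enumerate}
In this case, the numbers of prongs $k_i$ at the points where singular orbits cross $S$ satisfy $\sum(k_i-2)=-2\chi(S)$.
\end{thmintro}

The binding hypothesis can be removed at the cost of iterating the return map. Put
\[
L^s_n=\bigcup_{0\le j<n}\theta^{-j}(L^s),\qquad L^u_n=\bigcup_{0\le j<n}\theta^{j}(L^u),
\]
each iterate being taken where it is defined.

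\begin{thmintro}\label{thm:B}
Let $(P,X)$ be a building block with $\Lambda\neq\emptyset$, and let $\varphi$ be any gluing map with $P/\varphi$ connected. The following are equivalent.
\begin{enumerate}
\item For some smooth adjustment of $\varphi$ and some $n\ge1$, the pairs $(L^s_n,L^u_n)$ and $(L^s_{n+1},L^u_n)$ are grids.
\item For some adjustment $\varphi'$ of $\varphi$, the flow induced on $P/\varphi'$ is pseudo-Anosov.
\end{enumerate}
\end{thmintro}

Neither theorem assumes transitivity. We do not give a bound for $n$ in Theorem~\ref{thm:B}.

\subsection*{Applications of the Gluing Theorem}
When all the polygons are rectangles, no singular orbit crosses $S$.

\begin{corintro}\label{cor:C}
Suppose that $L^s$ and $L^u$ bind $S$, that all their complementary polygons are rectangles, and that there is no Reeb region. Then a smooth adjustment of $\varphi$ induces a pseudo-Anosov flow whose singular orbits all lie in the image of $\Lambda$. If there are none, the flow is Anosov.
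\end{corintro}

Together with the normalization of \cite[Proposition~2.17]{Pau}, this contains the gluing theorem of \cite{Pau}; see Section~\ref{sec:appl}. At the other extreme from filling laminations, we get a statement about isotopy classes, with no transversality assumption.

\begin{corintro}\label{cor:D}
Suppose that $\partial P$ is transverse to the flow, that $\Lambda$ is a finite union of periodic orbits, and that every component of $S\ssm L^s$ has negative Euler characteristic. Then every isotopy class of gluing maps for which the multicurves $L^s$ and $L^u$ fill $S$ contains a homeomorphism inducing a pseudo-Anosov flow.
\end{corintro}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} contains the definitions. In Section~\ref{sec:return} we show that, for a metric on $S$ with hyperbolic cusps, $\theta$ is arbitrarily strongly hyperbolic off compact subsets of its domain. In Section~\ref{sec:tight} we remove bigons between the iterated laminations until their complementary polygons stop splitting. This step is in the spirit of Handel--Miller theory \cite{CCF}. In Section~\ref{sec:coord} we identify each polygon with a complete flat cone. In Section~\ref{sec:spread} we insert a linear hyperbolic map, cut off slowly, in finitely many of these cones. The idea of spreading hyperbolicity from the laminations to the whole boundary is due to \cite{BBY} and is also used in \cite{Pau}. There it is carried out along the strips of one lamination; working in the polygons of the pair is what lets us do without strips. The theorems are proved in Section~\ref{sec:proofs}, and the corollaries in Section~\ref{sec:appl}.

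\section{Preliminaries: blocks, gluing maps and grids}\label{sec:prelim}

\subsection{Building blocks}
For $k\ge2$ let $\PP_k$ be the flat cone of angle $k\pi$, that is, the $k$-fold cover of $\R^2/\pm1$ branched at the origin. Thus $\PP_2=\R^2$. The coordinates $(x,y)$ are defined up to sign, so $\PP_k$ has a horizontal foliation, a vertical foliation and $2k$ quadrants. Let
\[
D_t(x,y)=(e^{-t}x,e^ty),
\]
acting on $\PP_k$ and preserving each quadrant. A \emph{prong map} is a map $\rho D_t$, where $t>0$ and $\rho$ is an isometry of $\PP_k$ preserving the horizontal foliation.

\begin{defi}[Building block]\label{def:block}
A \emph{building block} is a compact 3-manifold $P$ with a local flow $X^t$ without fixed points and a finite set of \emph{marked} periodic orbits, satisfying the following conditions.
\begin{enumerate}
\item Off the marked orbits, the flow is generated by a $C^1$ vector field $X$ transverse to $\partial P$. Near an interior marked orbit it is conjugate to the suspension of a prong map. Any other marked orbit lies in $\partial P$, and near it the flow is conjugate to
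\[
(z,\omega)\mapsto(D_{t\log2}\,z,\ \omega+t)\quad\text{on }\Delta\times\R/\Z,
\]
where $\Delta$ is a sector of some $\PP_k$ bounded by the diagonals of two quadrants. The conjugacies are $C^1$ off the marked orbits.

Give the normal bundle $\nu=TP/\R X$ a metric which is the flat one near the marked orbits. Blow up each marked orbit, replacing it by its set of normal directions. Then $\nu$ and the linearized flow extend continuously to the resulting compact space.
\item Let $\Lambda$ be the maximal invariant set. Over its full preimage in the blow-up there is a continuous invariant splitting $\nu=E^s\oplus E^u$ into lines, with $E^s$ uniformly exponentially contracted and $E^u$ uniformly exponentially expanded.
\item Let $\Pin$ and $\Pout$ be the parts of $\partial P$ where $X$ points inward and outward. The set $\Lin\subset\Pin$ of points which stay in $P$ in the future is a $C^1$ lamination, tangent to the lines of normal vectors bounded in the future. The same holds in the past for the corresponding set $\Lout\subset\Pout$.
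\end{enumerate}
\end{defi}

Here a $C^1$ lamination is one whose leaves are horizontal in local $C^1$ charts.

\begin{rmk}\label{rmk:blocks}
For a $C^2$ flow without singular orbits, (3) follows from (2); see \cite[Section~2.1]{BBY}. The normalized blocks of \cite[Definition~2.5]{Pau} are building blocks in our sense: every $\Delta$ is a half-plane, and the laminations are contained in smooth foliations.
\end{rmk}

\subsection{Gluing maps and adjustments}
Each end of $\Pin$ or $\Pout$ has coordinates $(r,\omega)$, where $r=|x|=|y|$. A \emph{gluing map} is a $C^1$ diffeomorphism $\varphi\colon\Pout\to\Pin$ which preserves these coordinates near the ends. In $P/\varphi$ the sectors fit together cyclically into cones of angle $k\pi$, and we require $k\ge2$. Any number of sectors may meet along one orbit, as happens for the weakly embedded tori of \cite{BF}.

Put $S=\Pin$, $L^s=\Lin$ and $L^u=\varphi(\Lout)$. Let $f\colon\Pin\ssm\Lin\to\Pout\ssm\Lout$ be the map obtained by following the flow, so that $\theta=\varphi f$. The iterate $\theta^n$ maps $S\ssm L^s_n$ onto $S\ssm L^u_n$. By convention $L^s_0=L^u_0=\emptyset$.

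\begin{defi}[Adjustment]
Let $h$ be a bi-Lipschitz homeomorphism of $S$ which is a $C^1$ diffeomorphism off a finite set, and which is isotopic to the identity with support in a compact subset of $S\ssm L^s$. The map $\varphi\circ fhf^{-1}$, extended by $\varphi$, is an \emph{adjustment} of $\varphi$. It is \emph{smooth} if the finite set is empty.
\end{defi}

The adjusted return map is $\theta h$. The following is immediate by induction on $j$.

\begin{rmk}\label{rmk:adjust}
Suppose that $h$ is supported in $S\ssm(L^s_a\cup L^u_b)$, with $a\ge1$. Replacing $\theta$ by $\theta h$ does not change $L^s_j$ for $j\le a$, nor $L^u_j$ for $j\le b+1$. It replaces $L^s_{a+1}$ by $h^{-1}(L^s_{a+1})$.
\end{rmk}

\subsection{Pseudo-Anosov flows}
We call a flow on a closed 3-manifold \emph{pseudo-Anosov} if it is $C^1$ off finitely many \emph{singular} periodic orbits, the return map to a local section at each of them is a prong map with $k\ge3$, and condition (2) of Definition~\ref{def:block} holds on the whole manifold blown up along these orbits. For an adjustment, it is understood that the exceptional points lie on singular orbits. This differentiable notion implies the usual topological one.

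\begin{lem}\label{lem:expansive}
A pseudo-Anosov flow is expansive. If it has no singular orbit, it is Anosov.
\end{lem}

\begin{proof}
The second assertion is Doering's criterion \cite{Do}: a nonsingular flow on a closed manifold is Anosov if its linearization on the normal bundle is hyperbolic.

For the first, given $N$, choose $T$ such that $|DX^{-T}v|+|DX^Tv|\ge N|v|$ for all $v\in\nu$. Suppose that two orbits stay very close after reparametrization. Take local sections along the first one at the times $iT$, and let $d_i$ be the length of the geodesic joining the two orbits in the $i$-th section. The holonomy between consecutive sections is linear near the singular orbits and uniformly $C^1$ elsewhere. So it maps a short geodesic to a curve whose length is at most twice the distance between its ends. For $N$ large, integration gives $d_{i-1}+d_{i+1}\ge3d_i$. Since $(d_i)$ is bounded, it vanishes.
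\end{proof}

By \cite{IM,Pat}, an expansive flow on a closed 3-manifold is a topological pseudo-Anosov flow. It has transverse weak stable and unstable foliations with prong singularities, and each weak leaf either is a plane or retracts onto its unique periodic orbit; see \cite[Chapter~1]{BM}.

We shall prove hyperbolicity with the rank two case of a theorem of Sacker and Sell.

\begin{thm}[\cite{SS}]\label{thm:SS}
Consider a continuous linear flow on a plane bundle over a compact metric space. Suppose that no nonzero vector has a bounded orbit, and that every fiber contains a vector unbounded in the future and a vector unbounded in the past. Then the bundle is the sum of two continuous invariant line bundles, one uniformly exponentially contracted and the other uniformly exponentially expanded.
\end{thm}

\subsection{Laminations and grids}
Identify $TS$ with $\nu|_S$. In an end of $S$ the normal metric is $2(dr^2+(\log2)^2r^2d\omega^2)$. We fix a complete smooth metric on $S$ which is given in the ends by
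\begin{equation}\label{eq:metric}
|v|=\frac{|v|_\nu}{r\,|\log r|}.
\end{equation}
Each end is then a hyperbolic cusp. In a cusp, the \emph{horizontal} and \emph{vertical} directions of $\nu$ make angles $\pm\pi/4$ with the circles $r=\mathrm{const}$. Let $\bar S$ be $S$ with one point added at each cusp. Limits of directions at such a point are taken in the horizontal and vertical frame.

From now on, a \emph{lamination} is a closed union of disjoint complete $C^1$ curves with a continuous tangent line field. It is an \emph{$s$-lamination} if its direction tends to the horizontal at the cusps. We then put $\bar L=L\cup\{\text{all cusps}\}$, and declare the tangent line of $\bar L$ at a cusp to be horizontal. We define \emph{$u$-laminations} in the same way with the vertical. In a binding pair $(L,L')$, the first is always an $s$-lamination and the second a $u$-lamination.

The components of $S\ssm(L\cup L')$ are called \emph{cells}. A cell is a polygon if its metric completion is a compact disc with finitely many corners; its sides and boundary points are taken in this completion. A $2k$-gon has $k$ \emph{$s$-sides} in $L$, alternating with $k$ \emph{$u$-sides} in $L'$. It is \emph{singular} if $k\ge3$.

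A $k$-prong singularity of a foliation will always be given by a bi-Lipschitz chart to $\PP_k$ which is a $C^1$ diffeomorphism off the singular point.

\begin{lem}\label{lem:binding}
Let $(L,L')$ be a binding pair.
\begin{enumerate}
\item Both laminations have half-leaves going up every cusp.
\item All but finitely many cells are rectangles, and $\sum(k-2)=-2\chi(S)$, the sum being over the cells.
\item If $(L,L')$ is a grid, there is a smooth foliation transverse to $L$ and vertical near the cusps, with one $k$-prong in each singular $2k$-gon and no other singularity.
\item Let $L''\subset L'$ be a sublamination. A ray of infinite length which is disjoint from $L''$, and tends to $\bar L''$ in position and direction, meets $L$.
\end{enumerate}
\end{lem}

\begin{proof}
A cell cannot contain a cusp. So one of the laminations has a point high in the cusp, and hence a half-leaf going up. This half-leaf meets the other lamination arbitrarily high, which proves (1).

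Choose a continuous metric for which $\bar L$ and $\bar L'$ are orthogonal. The line field tangent to $\bar L'$ and orthogonal to $\bar L$ extends continuously to a neighborhood of $\bar L\cup\bar L'$. By compactness this neighborhood contains all but finitely many cells. The index of the field around the boundary of a $2k$-gon is $1-k/2$, so these cells are rectangles. Extend the field over each remaining cell, with a single $k$-prong if $k\ne2$. The Poincar\'e--Hopf formula gives (2), and smoothing gives (3).

In (4), either the ray goes arbitrarily high in a cusp, and (1) applies, or long subarcs converge to a leaf of $L''$, which crosses $L$.
\end{proof}

We shall also use an elementary fact about a polygon with at least four sides and a lamination of it by compact arcs ending transversally on the $u$-sides. If each arc joins distinct $u$-sides, the arcs fall into finitely many parallel families, and the complementary pieces are polygons with at least four sides. If some arc has both ends on one side, an innermost such arc cuts off a bigon.

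\section{The return map}\label{sec:return}

\subsection{Definition and statement of the main proposition}

\begin{defi}[Saddle map]
Let $L$ be an $s$-lamination and $L'$ a $u$-lamination. A $C^1$ diffeomorphism $F\colon S\ssm L\to S\ssm L'$ is a \emph{saddle map} if the following properties hold, together with the symmetric ones for $F^{-1}$.
\begin{itemize}
\item[(S1)] Suppose that $p_i\to p\in\bar L$ and $F(p_i)\to q\in\bar L'$. Let $v_i$ be unit vectors at $p_i$ whose directions converge to a line other than $T_p\bar L$. Then $|DFv_i|\to\infty$, and the direction of $DFv_i$ tends to $T_q\bar L'$.
\item[(S2)] If a $C^1$ arc meets $L$ only at one endpoint, and does so transversally, its image has infinite length.
\end{itemize}
\end{defi}

\begin{prop}\label{prop:saddle}
Let $n\ge1$ and suppose that $L^s_{n-1}$ is transverse to $L^u$.
\begin{enumerate}
\item For $1\le j\le n$, the sets $L^s_j$ and $L^u_j$ are laminations and $\theta^j$ is a saddle map. Moreover $L^s_a$ is transverse to $L^u_b$ whenever $a+b\le n$.
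\item Consider a set of vectors $v\ne0$, based at points $p\in S\ssm L^s_n$, whose directions do not accumulate on a tangent line of $\bar L^s_n$. For $0\le j<n$, the ratio $|D\theta^jv|/|D\theta^{j+1}v|$ is bounded on this set, and tends to $0$ as $\theta^jp\to\bar L^s$. The symmetric statement holds for $\theta^{-1}$.
\end{enumerate}
\end{prop}

\subsection{One return}
The next lemma is a version of the crossing estimates of \cite{BBY} and \cite[Section~3]{Pau}. The metric \eqref{eq:metric} makes it valid in the cusps too.

\begin{lem}\label{lem:one}
The map $\theta$ is a saddle map.
\end{lem}

\begin{proof}
Extend $E^s$ and $E^u$ continuously to a small neighborhood $U$ of $\Lambda$ in the blow-up. Along orbit segments in $U$, a cone around $E^u$ is contracted and its vectors grow exponentially. Since $\Lambda$ is the maximal invariant set, every orbit segment in $P$ lies in $U$ except during a bounded time at each end.

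A vector high in a cusp whose direction is bounded away from the horizontal enters the unstable cone in bounded time, because the flow is linear there. In particular $L^s$ is an $s$-lamination, and likewise $L^u$ is a $u$-lamination.

Let $p_i$ and $v_i$ be as in (S1). The times $\tau_i$ taken to cross $P$ tend to infinity. The vectors $v_i$ enter the unstable cone in bounded time: we have just seen this if $p$ is a cusp, and if $p\in S$ it holds because the limit direction is not the stable one. They then grow exponentially for the normal metric, and their final directions tend to $T_q\bar L^u$. The conformal factor in \eqref{eq:metric} is bounded below, so $|D\theta v_i|\to\infty$ if $p\in S$. If $p$ is a cusp and $p_i=(r_i,\omega_i)$, then $|v_i|_\nu=r_i|\log r_i|$. The initial passage near the marked orbit multiplies this norm by at least $\mathrm{const}/r_i$. So $|D\theta v_i|\ge\mathrm{const}\,|\log r_i|\to\infty$.

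For (S2), let $\gamma\colon[0,1]\to S$ meet $L^s$ only at $p=\gamma(1)$, transversally. Suppose that $\theta\gamma$ has finite length. Then $f\gamma(s)$ converges to a point $q'\in\Pout$, and $q'\notin\Lambda$. For $s$ close to $1$, the normal component of $DX^t\gamma'(s)$ grows exponentially until the orbit exits. In one unit of time, the component along the flow changes by at most a constant times the normal one. Summing a geometric series gives $|DX^t\gamma'(s)|\le\mathrm{const}\,|D\theta\gamma'(s)|$ up to the exit time.

Let $\tau$ be the least exit time on $\gamma([s_0,1))$. As $s_0\to1$ we have $\tau\to\infty$, and the length of $X^\tau\gamma([s_0,1])$ tends to $0$. This arc contains a point close to $q'$ and the point $X^\tau(p)$, which is close to $\Lambda$. This is a contradiction. Reversing the flow gives the properties of $\theta^{-1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:saddle}}
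Transversality of $L^s_a$ and $L^u_b$ follows by applying $\theta^{-j}$ near a point of $\theta^j(L^u)$. For the rest of (1) it suffices, by induction, to prove the following. If $F_i\colon S\ssm L_i\to S\ssm L'_i$ ($i=1,2$) are saddle maps and $L'_1$ is transverse to $L_2$, then $F_2F_1$ is a saddle map.

The complement of its domain is $L_1\cup F_1^{-1}(L_2)$. This is a lamination: the leaves of $F_1^{-1}(L_2)$ are complete by (S2), and their directions tend to those of $\bar L_1$ by (S1). To check (S1), assume that $F_1(p_i)\to z\in\bar S$. If $z$ lies in only one of $\bar L'_1$ and $\bar L_2$, one of the two maps is a diffeomorphism near the limit point, and we apply (S1) to the other. If $z$ lies in both, we apply (S1) twice, using $T_z\bar L'_1\ne T_z\bar L_2$. Property (S2) is clear for an arc ending on $F_1^{-1}(L_2)$. An arc ending on $L_1$ is mapped by $F_1$ to a ray of infinite length asymptotically tangent to $\bar L'_1$. By (S1) and transversality, $|DF_2|$ is bounded below on its unit tangent vectors. The inverse is symmetric.

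For (2), take a sequence of vectors with $\theta^jp\to z$. If $z\notin\bar L^s$ the ratio is bounded. If $z\in\bar L^s$, by (S1) it suffices to see that the direction of $D\theta^jv$ stays away from $T_z\bar L^s$. For $j=0$ this is the hypothesis. If $j\ge1$ and $z\in\bar L^u_j$, this direction tends to $T_z\bar L^u_j$ by (S1) for $\theta^j$. If $z\notin\bar L^u_j$, then $p$ converges to $\theta^{-j}z\in L^s_n$, where the hypothesis applies. \qed

\section{Tightening the iterated laminations}\label{sec:tight}

\subsection{Statement of the main proposition}

\begin{defi}
The map $\theta$ is \emph{tight at depth $m$} if the pairs $(L^s_a,L^u_b)$ with $a,b\ge m$ and $a+b\le3m+1$ are grids, and they all have the same number of singular cells.
\end{defi}

\begin{prop}\label{prop:tight}\leavevmode
\begin{enumerate}
\item If $(L^s_n,L^u_n)$ and $(L^s_{n+1},L^u_n)$ are grids, then after a smooth adjustment $\theta$ is tight at some depth.
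\item If $(L^s,L^u)$ is a grid and there is no Reeb region, then after a smooth adjustment $(L^s_2,L^u_1)$ is a grid.
\end{enumerate}
\end{prop}

\subsection{Two lemmas}

\begin{lem}\label{lem:transfer}
Suppose that $(L^s_n,L^u_n)$ is a grid, and let $a,b\ge n$. Then $(L^s_{a+1},L^u_b)$ is a grid if and only if $(L^s_a,L^u_{b+1})$ is. In this case $\theta$ maps the cells of the first to those of the second and preserves the number of sides.
\end{lem}

\begin{proof}
By symmetry, assume that the first pair is a grid. The second is transverse, and $\theta$ induces a bijection between cells. By (S1), (S2) and Lemma~\ref{lem:binding}(4), the image of an arc ending transversally on $L^s$ meets $L^s_n$. Apply this to the $u$-sides of a cell of the first pair: it follows that the cell has no side on $L^s$. So $\theta$ is defined on its closure and maps it to a polygon of the same type.

A half-leaf of $L^u_{b+1}$ lies in $L^u$, or is the image of a half-leaf of $L^u_b$, or is the image of an arc ending on $L^s$. In each case it meets $L^s_a$. Half-leaves of $L^s_a$ already meet $L^u_b$.
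\end{proof}

A \emph{band} is a compact $C^1$ product family of parallel arcs, possibly reduced to one arc. A compact family of parallel arcs in a $C^1$ lamination extends to a band: patch local first integrals by a partition of unity, and fill the finitely many remaining gaps.

\begin{lem}[Minimal position]\label{lem:minimal}
Let $Q$ be a compact connected surface with nonempty boundary and corners, other than a disc with fewer than four corners. Let $\alpha$ and $\beta$ each be a finite disjoint union of bands of arcs with endpoints on $\partial Q$. Assume that:
\begin{itemize}
\item $\alpha$ and $\beta$ are transverse near $\partial Q$, and each boundary component is either a circle transverse to both, or is made of leaves of $\alpha$ and $\beta$ alternately;
\item in the universal cover, each leaf joins two distinct sides, and a leaf of $\alpha$ and a leaf of $\beta$ with a common endpoint have no other common point.
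\end{itemize}
Then there is a $C^1$ diffeomorphism $h$, isotopic to the identity with support in the interior of $Q$, such that $h^{-1}(\alpha)$ is transverse to $\beta$ and any two of their lifted leaves meet at most once.
\end{lem}

\begin{proof}
Adding leaves if necessary, assume that each side which is a leaf is the edge of a band of positive width. Give $Q$ a flat or hyperbolic metric with geodesic sides and right angles. Replace each leaf by the homotopic geodesic with the same endpoints. This gives new unions of bands $\alpha^*$ and $\beta^*$, because a normal Jacobi field which is positive at both ends is positive in between. They are transverse and their lifted leaves meet at most once. By isotopy extension, there are diffeomorphisms $h_\alpha$ and $h_\beta$, isotopic to the identity relative to $\partial Q$, which take each leaf of $\alpha$, respectively $\beta$, to its geodesic.

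At a common endpoint of two leaves, the sign of their intersection is that of their geodesics. Indeed the lifts are otherwise disjoint, so the sign is determined by the other endpoints. Hence, near $\partial Q$, we can extend $(\alpha,\beta)$ and $(\alpha^*,\beta^*)$ to transverse pairs of foliations with the same signs. Matching their first integrals gives a germ of diffeomorphism $h_0$, equal to the identity on $\partial Q$, which takes the leaves of both families to their geodesics. Sliding along the leaves of $\alpha$ in a collar, we make $h_\alpha=h_0$ near $\partial Q$. We do the same for $h_\beta$. Then $h=h_\alpha^{-1}h_\beta$ has the required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tight}(1)}
Suppose inductively that $(L^s_j,L^u_n)$ is a grid for $n\le j\le a+1$, where $a\ge n$. By Lemma~\ref{lem:transfer}, so is $(L^s_a,L^u_{n+1})$. Let $C$ be a cell of $(L^s_a,L^u_n)$. Then $\alpha=L^s_{a+1}\cap C$ consists of arcs joining distinct $u$-sides, and $\beta=L^u_{n+1}\cap C$ of arcs joining distinct $s$-sides. They are $C^1$ laminations in the open cell, being diffeomorphic images of parts of $L^s$ and $L^u$.

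The laminations $L^s_{a+1}$ and $L^u_{n+1}$ are transverse near $\bar L^s_a\cup\bar L^u_n$. As in Lemma~\ref{lem:binding}, a neighborhood of this set carries a line field tangent to the second and transverse to the first. All but finitely many cells lie in this neighborhood. In these cells, a leaf of $\alpha$ and a leaf of $\beta$ meet at most once, by the index formula.

In each remaining cell, cut off thin collars of the sides along leaves of $\alpha$ and $\beta$, adding an auxiliary leaf if a side is not accumulated. In the collars the two families cross as in a product. In the smaller polygon, extend them to bands and apply Lemma~\ref{lem:minimal}. Let $h$ be the product of the resulting diffeomorphisms.

By Remark~\ref{rmk:adjust}, the pair $(L^s_{a+1},L^u_{n+1})$ of $\theta h$ is a grid. Indeed its cells are obtained by cutting first along arcs which join distinct $u$-sides, and then along arcs which join distinct $s$-sides of the pieces. By Lemma~\ref{lem:transfer}, $(L^s_{a+2},L^u_n)$ is a grid. The grids $(L^s_j,L^u_n)$ with $j\le a+1$ are unchanged up to diffeomorphism, so the induction continues.

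Let $N(a)$ be the number of singular cells of $(L^s_a,L^u_n)$ in this process. Cutting a polygon preserves $\sum(k-2)$, so $N(a)$ is nondecreasing. It is at most $-2\chi(S)$. Choose $m\ge n$ such that $N(a)$ is constant for $a+n\ge2m$, and stop the process once $(L^s_{3m+1-n},L^u_n)$ is a grid. By Lemma~\ref{lem:transfer}, the map obtained is tight at depth $m$. \qed

\subsection{Proof of Proposition~\ref{prop:tight}(2)}\label{sub:regions}
Let $R$ be a component of $S\ssm L^s$, and let $R'=\theta(R)$. Put $\beta=L^u\cap R$ and $\alpha=\theta^{-1}(L^s\cap R')$. By (S1), the direction of $\alpha$ tends to that of $\bar L^s$ off compact subsets of $S\ssm L^s$. So, by the index argument above, for all but finitely many $R$ the families $\alpha$ and $\beta$ are transverse and their lifted leaves meet at most once. We shall arrange the same in each remaining region by a compactly supported isotopy of $\alpha$. This suffices: half-leaves of $\alpha$ meet $L^u$ by Lemma~\ref{lem:binding}(4), so $\alpha$ will cut each cell of $(L^s,L^u)$ along arcs joining distinct $u$-sides.

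\subsubsection*{Step 1: The ends of $R$}
The leaves of $\beta$ are essential compact arcs in the completion of $R$. They cut it into polygons, of which finitely many are not rectangles, so they form finitely many parallel families. Hence the completion is a compact surface with finitely many boundary points removed. We call these ends \emph{spikes}. The same holds for $R'$.

By (S1) and (S2), a transversal ending on a boundary leaf $\sigma$ of $R$ is mapped to an infinite ray running along the boundary of $R'$. This ray spirals onto a closed boundary leaf or goes out a spike. By continuity, the leaf or spike depends only on $\sigma$. The same holds for $\theta^{-1}$. A collar of a closed leaf is a neighborhood of an end of the open surface, and a spike is not. So $\theta$ matches closed boundary leaves with closed boundary leaves. An arc of $L^s$ which crosses a spike of $R'$ far out pulls back to a line which follows a noncompact boundary leaf of $R$ and goes out the two adjacent spikes. Thus the noncompact boundary leaves of each region correspond to the spikes of the other.

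Cut off each spike of $R$ far out along a leaf of $\beta$, and each spike of $R'$ along a leaf of $\alpha$. Extend the remaining leaves of $\beta$ to finitely many bands in the completion of $R$, and those of $\alpha$ to bands in the completion of $R'$.

Near a closed boundary leaf of $R$, choose a submersion $x$ to $\R/\Z$ which is constant on the leaves of $\beta$ and restricts to a coordinate on the boundary circle. Choose $y$ in the same way for $\alpha$, using $R'$, with the same degree as $x$. The difference $y-x$ is real valued. By (S1) and (S2), near the end we have $dx\wedge dy\ne0$ and $y-x\to\pm\infty$. So the lifted end is a half-plane $\{\pm(y-x)\ge c\}$, in which $\alpha$ is horizontal and $\beta$ is vertical. Cut it off along the circle $y-x=\pm c$.

What remains is a compact surface $Q$ with corners. It is not a disc with fewer than four corners, since $(L^s,L^u)$ has no bigon. The leaves which miss the interior of $Q$ lie in the spikes of $R$ or $R'$, and their lifts meet each lifted leaf of the other family at most once.

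\subsubsection*{Step 2: The choice of $c$}
We claim that for $c$ large the following holds.
\begin{itemize}
\item[($*$)] Two lifted leaves which meet in one of the half-planes $\{\pm(y-x)\ge c\}$ have no other common point.
\end{itemize}
The M\"obius band bounded by a closed leaf is excluded by hypothesis. Suppose that $R$ is an annulus bounded by closed leaves. Then $x$ and $y$ can be defined on all of $R$. Since $R$ is not a Reeb region, $y-x$ tends to $+\infty$ at one end and to $-\infty$ at the other. As $y-x$ has the same value at all common points of two lifted leaves, ($*$) follows.

In all other cases, two distinct half-planes are joined by only finitely many lifted bands. Fix a first value of $c$ and a lifted band $A$ of $\alpha$. All but finitely many lifted bands $B$ of $\beta$ miss the compact part of $A$ lying over $Q$, and share at most one half-plane with $A$. For these, a leaf of $A$ and a leaf of $B$ meet at most once. For each of the finitely many others, $A\cap B$ is compact. There are finitely many $A$ up to deck transformations, so we can increase $c$ until all these compact sets miss the half-planes. This proves ($*$).

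\subsubsection*{Step 3: Conclusion}
By ($*$), Lemma~\ref{lem:minimal} applies to $Q$. After the isotopy, two lifted leaves meet at most once over $Q$. If they meet in the interior of a half-plane, their arcs over $Q$ were disjoint before the isotopy, by ($*$). The parity of the intersection number is preserved, so these arcs are still disjoint. Hence any two lifted leaves meet at most once. \qed

\section{Flat coordinates on the cells}\label{sec:coord}

In this section and the next, $\theta$ is tight at depth $m$. In particular Proposition~\ref{prop:saddle} applies with $n=2m+1$. Put
\[
\Omega=S\ssm(L^s_m\cup L^u_m),\qquad \Omega_1=\Omega\cap\theta^{-1}(\Omega)=S\ssm(L^s_{m+1}\cup L^u_m).
\]
A \emph{cell} now means a component of $\Omega$. For a vector $v$ we write $v_j=D\theta^jv$. A sequence of points $p$ \emph{tends to infinity in $\Omega$} if it leaves every compact subset of $\Omega$. Up to a subsequence, this means that $\theta^jp\to\bar L^s$ for some $-m\le j<m$.

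\subsection{Statement of the main proposition}
A \emph{chart} of a $2k$-gon $C$ is a locally bi-Lipschitz homeomorphism from the open polygon onto $\PP_k$ which is a $C^1$ diffeomorphism, except at the preimage of the origin when $k\ge3$. We shall put two charts on each cell, $\chi^-$ for arriving and $\chi^+$ for leaving. We write $\xi^\pm=(\chi^\pm)^*|dx|$ and $\eta^\pm=(\chi^\pm)^*|dy|$.

\begin{prop}\label{prop:charts}
There are charts $\chi^\pm$ on the cells, an adjustment $\theta_1=\theta h_1$ with $h_1$ compactly supported in $\Omega_1$, and a constant $K\ge1$ with the following properties.
\begin{enumerate}
\item We have $\chi^+=\chi^-$ off a compact subset of $\Omega$. If $p_i$ tends to a boundary point $z$ of a cell and $t_i$ is bounded, every limit point of $(\chi^+)^{-1}D_{t_i}\chi^-(p_i)$ lies on exactly the same closed sides as $z$.
\item The map $\theta_1$ takes the $\chi^+$-origins of the singular cells bijectively to their $\chi^-$-origins, and is an isometry in these charts near them. Elsewhere it is a $C^1$ diffeomorphism.
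\item We have $\xi^\pm(v)\le K|v_{-m}|$ and $\eta^\pm(v)\le K|v_m|$.
\item For $q\in\Omega_1$, $v\in T_qS$, $p=\theta_1(q)$ and $w=D\theta_1v$,
\begin{equation}\label{eq:cross}
\begin{aligned}
\eta^+(v)&\le u(q)\,\eta^-(w)+e^+(q)\,\xi^+(v),\\
\xi^-(w)&\le s(q)\,\xi^+(v)+e^-(p)\,\eta^-(w).
\end{aligned}
\end{equation}
Here $u,s,e^\pm$ are nonnegative functions bounded by $K$. The functions $e^\pm$ are defined on $\Omega$ and tend to $0$ at infinity in $\Omega$. Moreover $u(q)\to0$ as $\theta^mq\to\bar L^s$, and $s(q)\to0$ as $\theta^{-m}q\to\bar L^s$.
\item At points of $\Omega$, we have $\eta^+\le e^+\xi^+$ on vectors tangent to $L^s_{m+1}$, and $\xi^-\le e^-\eta^-$ on vectors tangent to $L^u_{m+1}$.
\end{enumerate}
\end{prop}

The coordinate $x$ records the position of a point $m$ steps in the past, and $y$ its position $m$ steps in the future. By (S2), the sides of the cell are then at infinity.

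\subsection{Measured foliations of a polygon}
A \emph{horizontal foliation} of a $2k$-gon is a $C^1$ foliation of its interior with the following properties. Its line field extends continuously to the boundary, tangent to the $s$-sides and transverse to the $u$-sides. If $k\ge3$, it has a single $k$-prong, whose prongs end on distinct $u$-sides. All other leaves are arcs parallel to an $s$-side.

It is \emph{measured} if it has a transverse measure $\eta$ with positive continuous density, equal to $|dy|$ in the prong chart, and infinite near each $s$-side. Vertical measured foliations, with measure $\xi$, are defined symmetrically.

\begin{lem}\label{lem:polygon}
Given a horizontal and a vertical measured foliation of a polygon, there are charts $\chi^\pm$ with $(\chi^-)^*|dy|=\eta$ and $(\chi^+)^*|dx|=\xi$, which agree off a compact set. Near the respective singular points they are the given prong charts, up to isometry. If $k=2$ and the foliations are transverse, we can take $\chi^+=\chi^-$.
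\end{lem}

\begin{proof}
Let $|y|$ be the $\eta$-distance to the singular leaf, or to a chosen leaf if $k=2$. It extends continuously to the closed polygon, with value $\infty$ exactly on the $s$-sides. Define $|x|$ in the same way. The foliations are transverse near the boundary. For large $c$, each leaf in $\{|y|\ge c\}$ is transverse to the vertical foliation, and along it $x$ runs from $-\infty$ to $+\infty$. The symmetric statement holds in $\{|x|\ge c\}$. So $(x,y)$ identifies $\{\max(|x|,|y|)\ge c\}$ with the corresponding subset of $\PP_k$.

To define $\chi^-$, keep $y$, and replace $x$ on the remaining compact set by a function with nonzero derivative along the horizontal leaves, given by the prong chart near the singular point. This is a monotone interpolation along each leaf. Define $\chi^+$ symmetrically. In the transverse case with $k=2$, the map $(x,y)$ is a proper local diffeomorphism to $\R^2$, hence a chart.
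\end{proof}

\subsection{Proof of Proposition~\ref{prop:charts}}
\subsubsection*{Step 1: Foliations}
Apply Lemma~\ref{lem:binding}(3) to the grid $(L^s_{2m+1},L^u_m)$, and its symmetric version to $(L^s_m,L^u_{2m+1})$. We get singular foliations $F^u$, transverse to $\bar L^s_{2m+1}$, and $F^s$, transverse to $\bar L^u_{2m+1}$. Put
\[
G^u=\theta^m(F^u),\qquad G^s=\theta^{-m}(F^s).
\]
By (S1), the line field of $G^s$ extends continuously to each closed cell, tangent to the $s$-sides. It is transverse to the $u$-sides. By the index formula, $\sum(k_i-2)=k-2$ for its singularities in a $2k$-gon. By tightness, $G^s$ has as many singularities as there are singular cells. So it has exactly one $k$-prong in each singular $2k$-gon, and none in the rectangles.

No leaf of $G^s$ converges to a point of an $s$-side. Such a half-leaf would have finite length. By Proposition~\ref{prop:saddle}(2), so would its image under $\theta^m$. This image would be an arc of $F^s$ ending transversally on $L^u_m$, contrary to (S2) for $\theta^{-m}$. The index formula excludes closed leaves, loops at the singular point, and leaves or pairs of prongs with both ends on one side. By the Poincar\'e--Bendixson theorem, $G^s$ is therefore a horizontal foliation of each cell. In the same way $G^u$ is vertical on each cell. On each component of $\Omega_1$, the same argument shows that $G^u$ is vertical and $\theta^{-1}(G^s)$ is horizontal.

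\subsubsection*{Step 2: Measures}
On a rectangle, define the transverse measure $\eta$ of $G^s$ by length along the $\theta^m$-image of one $u$-side. On a singular cell, use the same definition near each $s$-side, use the prong chart near the singular leaf, and interpolate. By (S2), $\eta$ is infinite near the $s$-sides. Define $\xi$ symmetrically.

The arcs of $F^s$ in $S\ssm L^u_{2m}$ have uniformly bounded length. High in the cusps this follows from Lemma~\ref{lem:binding}(1). Elsewhere, a limit of longer and longer arcs would contradict the description of the leaves in Step~1. The foliation $F^s$ is smooth, and standard in the cusps and at the prongs. So its holonomy along these arcs has uniformly bounded derivative. Since $L^u_{2m}$ is uniformly transverse to $F^s$, we obtain the first of the following estimates, and the second is symmetric:
\begin{equation}\label{eq:comp}
\eta(v)\asymp\operatorname{dist}(v_m,TF^s),\qquad \xi(v)\asymp\operatorname{dist}(v_{-m},TF^u).
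\end{equation}
The constants are independent of the cell.

\subsubsection*{Step 3: The charts and the map $h_1$}
By (S1) for $\theta^{2m}$, the foliations $G^s$ and $G^u$ are transverse off a compact subset of $\Omega$. Lemma~\ref{lem:polygon} gives charts with $\eta^-=\eta$ and $\xi^+=\xi$, which agree off a compact subset of $\Omega$. Item (1) follows, because $D_t$ preserves the quadrants and multiplies $|x|$ and $|y|$ by bounded factors. Item (3) follows from \eqref{eq:comp} where the charts agree, and from compactness elsewhere.

Likewise, $G^u$ and $\theta^{-1}(G^s)$ are transverse off a compact subset of $\Omega_1$. On each component of $\Omega_1$, Lemma~\ref{lem:polygon} applied to $\theta^*\eta$ and $\xi$ gives charts $\psi^\pm$. Put $h_1=(\psi^-)^{-1}\psi^+$. It is compactly supported in finitely many discs, so it defines an adjustment. It satisfies (2), and $(\psi^+)^*|dx|=\xi$, $(\psi^+)^*|dy|=\theta_1^*\eta$.

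\subsubsection*{Step 4: Estimates}
On a compact subset of $\Omega_1$ we have $\xi^+(v)+\eta^-(w)\asymp|v|$ by Step~3. So \eqref{eq:cross} holds there with bounded coefficients.

Off a large compact set $\theta_1=\theta$. Write $v=v^u+v^s$, with $v^u$ tangent to $G^u$ and $v^s$ tangent to $\theta^{-1}(G^s)$. By (S1) for $\theta^{2m+1}$, the vector $v^u_{m+1}$ is almost tangent to $\bar L^u_{2m+1}$, and $v^s_{-m}$ is almost tangent to $\bar L^s_{2m+1}$. So \eqref{eq:comp} gives
\[
\eta^-(w)\asymp|v^u_{m+1}|,\qquad \xi^+(v)\asymp|v^s_{-m}|.
\]
By (3), the inequalities \eqref{eq:cross} hold, up to a constant factor, with
\[
u=\frac{|v^u_m|}{|v^u_{m+1}|},\quad e^+=\frac{|v^s_m|}{|v^s_{-m}|},\quad
s=\frac{|v^s_{1-m}|}{|v^s_{-m}|},\quad e^-=\frac{|v^u_{1-m}|}{|v^u_{m+1}|}.
\]
Proposition~\ref{prop:saddle}(2), applied to $F^u$ and to $F^s$, shows that these ratios are bounded and have the limits stated in (4).

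Finally let $v$ be tangent to $L^s_{m+1}$ at $q\in\Omega$. Then $v_{-m}$ is tangent to $L^s_{2m+1}$, so $\xi^+(v)\asymp|v_{-m}|$. Also $v_m$ is tangent to $L^s$, which is transverse to $L^u_{2m}$. By Proposition~\ref{prop:saddle}(2) for $\theta^{-1}$, the ratio $|v_m|/|v_{-m}|$ is bounded and tends to $0$ at infinity in $\Omega$. This defines $e^+$ on $\Omega\ssm\Omega_1$ and proves the first half of (5). The second half is symmetric. \qed

\subsection{The boundary of a cell}

\begin{lem}\label{lem:sides}
Let $C$ be a cell and $-m\le j<m$. There is a union $\Gamma$ of closed sides of $C$ with the following property. When $p\in C$ tends to a boundary point $z$, the point $\theta^jp$ tends to $\bar L^s$ if $z\in\Gamma$, and stays in a compact subset of $S\ssm L^s$ otherwise.
\end{lem}

\begin{proof}
We have $\theta^jp\to\bar L^s$ if and only if $\theta^{j+1}p\to\bar L^u$. So by symmetry we may assume $j\ge0$. If $z\notin L^s_{j+1}$, then $\theta^jp$ converges in $S\ssm L^s$. If $z$ is on a side contained in $\theta^{-j}(L^s)$, it converges to a point of $L^s$.

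There remains the case where $z$ is on a side $\sigma\subset L^s_j$. By (S2), $\theta^j$ maps the end of a $u$-side adjacent to $\sigma$ onto a half-leaf $\lambda$ of $L^u_{m+j}$, which misses $L^s$. The leaf of $G^s$ through $p$ joins $p$ to this $u$-side. By Proposition~\ref{prop:saddle}(2), the length of its $\theta^j$-image tends to $0$. So $\theta^jp$ is asymptotic to points going to the end of $\lambda$.

By transversality, the tail of $\lambda$ cannot approach a point of $L^s$. If it gets high enough in a cusp, it goes up forever. Hence $\lambda$ either tends to a cusp or stays in a compact subset of $S\ssm L^s$. This alternative depends only on $\sigma$.
\end{proof}

\section{Spreading the hyperbolicity}\label{sec:spread}

\begin{prop}\label{prop:spread}
If $\theta$ is tight at some depth, then some adjustment induces a pseudo-Anosov flow. If there is no singular cell, the adjustment is smooth.
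\end{prop}

\subsection{Choice of the parameters}
Take the data of Proposition~\ref{prop:charts}, and put
\[
\ell=4m,\qquad \delta=\frac1{2(2\ell+3)K^\ell}.
\]
Choose an open neighborhood $U$ of $\bar L^s$ such that $u(q)\le\delta$ when $\theta^mq\in U$, and $s(q)\le\delta$ when $\theta^{-m}q\in U$. Then choose a compact set $Z\subset\Omega$ which contains:
\begin{itemize}
\item the support of $h_1$, the origins of the singular cells, and the points where $\chi^+\ne\chi^-$;
\item the points where $e^+>\delta$ or $e^->\delta$;
\item the points $p\in\Omega$ such that $\theta^jp\notin U$ for all $-m\le j<m$.
\end{itemize}
Let $\cB$ be the finite set of cells which meet $Z$.

Two parameters remain: a large $T$, and then a small $\epsilon$. Let $\rho\colon\R\to[0,T]$ be smooth, equal to $T$ on $(-\infty,T+\log T]$ and to $0$ near $+\infty$, with $|\rho'|\le\epsilon$. On $\PP_k$ define
\[
\Phi(z)=D_{t(z)}z,\qquad t(z)=\rho(\log|z|).
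\]
Differentiating gives
\begin{equation}\label{eq:DPhi}
D\Phi=D_{t(z)}(\mathrm{Id}+E),\qquad\|E\|\le\epsilon .
\end{equation}
So on $\R^2$ the map $\Phi$ is a compactly supported local diffeomorphism, hence a diffeomorphism. It commutes with $-1$, and the map on $\PP_k$ is its lift.

Put $g=(\chi^+)^{-1}\Phi\chi^-$ on the cells of $\cB$, and $g=\mathrm{Id}$ elsewhere. Our adjustment is
\[
\theta'=\theta_1g=\theta h,\qquad h=h_1g.
\]
The map $h$ is compactly supported in finitely many cells. By Proposition~\ref{prop:charts}(2), $\theta'$ permutes the $\chi^-$-origins of the singular cells, and the return map at each of them is a prong map. These points give the new singular orbits.

Consider a $\theta'$-orbit $(p_i)$. When $p_i\in\Omega$, put $q_i=g(p_i)$. Put $t_i=t(\chi^-p_i)$ if the cell of $p_i$ is in $\cB$, and $t_i=0$ otherwise. In both cases $\chi^+(q_i)=D_{t_i}\chi^-(p_i)$. For $T$ large, $t_i=T$ whenever $p_i$ or $q_i$ is in $Z$. If also $Ke^{-T}\le\delta$, we get
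\begin{equation}\label{eq:offdiag}
e^{-t_i}e^+(q_i)\le\delta,\qquad e^{-t_i}e^-(p_i)\le\delta .
\end{equation}
When $p_i,p_{i+1}\in\Omega$, put
\[
u_i=e^{-(t_i+t_{i+1})/2}u(q_i),\qquad s_i=e^{-(t_i+t_{i+1})/2}s(q_i).
\]

\begin{lem}\label{lem:gain}
For $T$ large, independently of $\epsilon$, every orbit segment $p_0,\dots,p_\ell$ in $\Omega$ has $u_i\le\delta$ for some $i<\ell$, and $s_{i'}\le\delta$ for some $i'<\ell$.
\end{lem}

\begin{proof}
We treat $u_i$; reversing time gives the statement for $s_{i'}$. Suppose that along a sequence $T\to\infty$ there are segments with all $u_i>\delta$. Then $\theta^mq_i\notin U$ for $i<\ell$, and all $t_i$ are at most $2\log(K/\delta)$.

If none of $p_{2m},\dots,p_{4m}$ were in a cell of $\cB$, these points would form a $\theta$-orbit. Then $\theta^jp_{4m}=\theta^mq_{3m+j}\notin U$ for $-m\le j<m$, so $p_{4m}\in Z$, a contradiction. After passing to a subsequence, there is thus a fixed $i_0\ge2m$ such that $p_{i_0}$ lies in a fixed cell of $\cB$. Since $t_{i_0}<T$, we have $|\chi^-p_{i_0}|>T$. So $p_{i_0}$ tends to infinity in $\Omega$.

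Pass to a further subsequence so that all the points considered converge. For such a sequence of points $p\in\Omega$, let $J(p)$ be the set of $j\in\{-m,\dots,m-1\}$ with $\theta^jp\to\bar L^s$. We have $J(p_{i_0})\ne\emptyset$. Moreover $J(q_i)=J(p_i)$ for all $i$. Outside $\cB$ this is trivial. In a cell of $\cB$ it follows from Proposition~\ref{prop:charts}(1) and Lemma~\ref{lem:sides}, because $t_i$ is bounded.

Let $j\in J(p_i)$ with $i\ge1$. Then $q_{i-1}$ eventually leaves the support of $h_1$, so $p_i=\theta q_{i-1}$. Since $\theta^mq_{i-1}\notin U$, we have $j\ne m-1$. Therefore $j+1\in J(q_{i-1})=J(p_{i-1})$. Starting from $i_0$, this argument can be applied $2m$ times, which is impossible.
\end{proof}

We fix such a $T$, and then $\epsilon$ such that $2(1+K)e^T\epsilon\le\delta$.

\subsection{The linear estimate}
By Remark~\ref{rmk:adjust}, $\theta'$ has the same $L^s_m$ and $L^u_m$ as $\theta$. So, on a maximal $\theta'$-orbit, $p_i\in\Omega$ if and only if $p_{i-m}$ and $p_{i+m}$ are defined. These indices form an interval $I$. Assume that the orbit is not singular, and let $(v(i))$ be an orbit of $D\theta'$ over it. For $i\in I$, let $x_i$ and $y_i$ be the absolute values of the two components of
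\[
D_{t_i/2}\,D\chi^-v(i).
\]

\begin{lem}\label{lem:linear}
Let $I'\subset I$ be a nonempty interval on which $x_i$ and $y_i$ are bounded. If $I'$ has a last index $i$, assume that $v(i)$ is mapped by $Dg$ to a tangent vector of the lamination $L^s_{m+1}$ of $\theta$. If $I'$ has a first index $i$, assume that $v(i)$ is tangent to $L^u_{m+1}$ or that $x_i=0$. Then $v=0$.
\end{lem}

\begin{proof}
Let $\mu$ be the supremum of the $x_i$ and $y_i$ on $I'$. We have $\xi^-(v(i))=e^{t_i/2}x_i$ and $\eta^-(v(i))=e^{-t_i/2}y_i$. By \eqref{eq:DPhi}, the numbers $e^{t_i/2}\xi^+(Dg\,v(i))$ and $e^{-t_i/2}\eta^+(Dg\,v(i))$ differ from $x_i$ and $y_i$ by at most $2e^T\epsilon\mu$. Substituting in \eqref{eq:cross}, and using \eqref{eq:offdiag} and the choice of $\epsilon$, gives
\[
y_i\le u_i\,y_{i+1}+2\delta\mu,\qquad x_{i+1}\le s_i\,x_i+2\delta\mu .
\]
By Proposition~\ref{prop:charts}(5), we also have $y_i\le2\delta\mu$ at a last index, and $x_i\le2\delta\mu$ at a first index.

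Iterate the inequality for $y_i$ until we meet a factor $u_j\le\delta$ or the last index. By Lemma~\ref{lem:gain} this takes at most $\ell$ steps. As all $u_j\le K$,
\[
y_i\le K^\ell\delta\mu+2(\ell+1)K^\ell\delta\mu=\mu/2 .
\]
Iterating backward gives $x_i\le\mu/2$. Hence $\mu=0$.
\end{proof}

\begin{lem}\label{lem:bounded}
Suppose that the normal vector corresponding to $v$ is bounded along the flow. Then $x_i$ and $y_i$ are bounded on $I$. The same holds for the future alone and for the past alone.
\end{lem}

\begin{proof}
First, $|v(i)|$ is bounded for the metric of $S$. This needs an argument only at a point $(r,\omega)$ of a cusp. In the linear model of the glued flow, the vertical component of the normal vector is multiplied by about $1/r$ before the orbit leaves the model. So is the horizontal component in the past. Thus $|v(i)|_\nu\le\mathrm{const}\cdot r$, and \eqref{eq:metric} gives the bound.

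By Proposition~\ref{prop:charts}(3), it remains to bound $|D\theta^{\pm m}v(i)|$. If the points $\theta^jp_i$ with $0\le j<m$ avoid the support of $h$, then $D\theta^mv(i)=v(i+m)$. Otherwise let $j$ be the first index at which they meet it. Then $D\theta^jv(i)=v(i+j)$, and $D\theta^{m-j}$ is bounded on this compact subset of $\Omega$. The past is treated in the same way, using that $h$ is bi-Lipschitz.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spread}}
Blow up the singular orbits of the glued flow. We check the hypotheses of Theorem~\ref{thm:SS} for the normal bundle. They hold over $\Lambda$ and over the new singular orbits. Every other orbit meets $S$ in a nonsingular $\theta'$-orbit $(p_i)$.

Let $v$ be a bounded orbit of normal vectors over it. If $(p_i)$ has a last point, that point is on $L^s$ and $v$ is tangent to $L^s$ there. Likewise $v$ is tangent to $L^u$ at a first point. If $I=\emptyset$, the orbit has at most $2m$ points and is also a $\theta$-orbit. Then $v=0$, because $L^s_{2m}$ is transverse to $L^u$. If $I\ne\emptyset$, the endpoint conditions of Lemma~\ref{lem:linear} hold for $I'=I$, since $h_1$ is supported in $\Omega_1$ and $g$ in $\Omega$. By Lemma~\ref{lem:bounded}, again $v=0$.

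If $(p_i)$ has a last point, a vector transverse to $L^s$ there is unbounded in the future. Otherwise $I$ contains a half-line $I'=[i_0,\infty)$. A nonzero vector with $x_{i_0}=0$ is then unbounded in the future, by Lemmas~\ref{lem:linear} and~\ref{lem:bounded}. For the past, take $y_{i_0}=0$ and $I'=(-\infty,i_0]$; the proof of Lemma~\ref{lem:linear} applies unchanged, since it uses only $y_{i_0}\le2\delta\mu$ at the last index.

By Theorem~\ref{thm:SS}, the flow is pseudo-Anosov. If there is no singular cell, all the maps used are $C^1$ diffeomorphisms. \qed

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}

In both theorems, (1) implies (2) by Propositions~\ref{prop:tight} and~\ref{prop:spread}. For the converses, assume that an adjustment induces a pseudo-Anosov flow on the glued manifold $M$, and write $\theta$ for its return map. The weak foliations trace transverse singular foliations $\cF^s$ and $\cF^u$ on $S$, which contain all the $L^s_n$ and $L^u_n$. By continuity of the splitting, their directions tend to the horizontal and the vertical at the cusps.

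\subsection{End of the proof of Theorem~\ref{thm:A}}
All singularities have negative index. So, in the universal cover of a component of $S$, a leaf of $\cF^s$ and a leaf of $\cF^u$ meet at most once. This excludes bigons.

Suppose that $R$ is a Reeb region. In its universal cover, a leaf of $\theta^{-1}(L^s)$ has both ends going in the same direction, one along each boundary line. This also holds for a M\"obius band, whose deck transformation exchanges the boundary lines and preserves that direction. Since the laminations bind, an arc of $L^u$ crosses $R$. A translate of its lift far in that direction meets the leaf twice, a contradiction.

The formula for the prongs is the Poincar\'e--Hopf formula for $\cF^s$. \qed

\subsection{End of the proof of Theorem~\ref{thm:B}}
For a transitive flow the next lemma is standard. In general it uses the surface $S$.

\begin{lem}\label{lem:dense}
The unions $\bigcup_nL^s_n$ and $\bigcup_nL^u_n$ are dense in $S$.
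\end{lem}

\begin{proof}
The first union is $W^s(\Lambda)\cap S$, the stable manifold being taken in $M$. Suppose that it is not dense.

\emph{Step 1: An unstable lamination missing $\Lambda$.}
Choose $p$ outside the closure of $W^s(\Lambda)$ and outside the stable leaves of the singular orbits. Its forward orbit accumulates on a regular point. Let $W$ be the weak unstable leaf of that point in the complement of the singular orbits. Every point of $\overline W$ is a limit of images, at times tending to $+\infty$, of points of a small weak unstable disc around $p$. A slightly larger disc still misses $W^s(\Lambda)$, and its images contain unstable discs of definite size around these points. Hence $\overline W\cap\Lambda=\emptyset$.

So $A=\overline W\cap S$ is compact and nonempty, all iterates of $\theta$ are defined on it, and $\theta(A)=A$. It is a union of leaves and singular points of $\cF^u$. Backward iteration contracts these leaves, so none is closed or joins two singular points. Since $M$ is connected and $\Lambda\ne\emptyset$, the set $\overline W$ is not a neighborhood of all its regular points. Therefore some leaf $\lambda\subset A$ is isolated in $A$ on one side, which we call its free side.

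\emph{Step 2: The leaf $\lambda$ is periodic.}
This is the classical argument for boundary leaves of attractors. Let $z\in\lambda$. Since $\theta^{-1}$ expands $\cF^s$, for large $n$ the point $\theta^{-n}z$ bounds a stable segment of definite length whose interior misses $A$. If these points accumulate only on singular points, $\lambda$ is a prong and is periodic. Otherwise two of them lie in one small flow box and have the same free side, so they lie on the same plaque. In both cases $\lambda$ contains a ray, issuing from a periodic point, which is preserved with its free side by some $\theta^n$, $n>0$.

\emph{Step 3: An invariant band.}
Consider the stable segments which leave this ray on the free side, up to their first return to $A$. Their lengths tend to $0$ along the ray. Otherwise, by compactness, segments of definite length would start in the same direction from distinct nearby plaques, and one would cross the plaque of another. Only finitely many of the segments reach a singular point. So, far along the ray, they fill a band $[0,\infty)\times[0,1]$ whose horizontal lines lie in leaves of $\cF^u$ and whose two edges lie in $A$. The map $\theta^n$ sends a tail of this band into the band. It induces an increasing homeomorphism $\sigma$ of the leaf space $[0,1]$.

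\emph{Step 4: The contradiction.}
A fixed point of $\sigma$ gives a loop in a weak unstable leaf, made of an orbit segment with $n$ returns and an arc in the band. The holonomy of this loop is the germ of $\sigma$. In the complement of the boundary orbits, the loop has intersection number $n>0$ with $S$.

The weak leaf cannot contain a boundary orbit. Otherwise we could move the loop, within a half-leaf, into a local unstable separatrix of that orbit, which misses $S$. So the loop is homotopic in its leaf to a multiple of a periodic orbit which crosses $S$, and the multiple is positive. The holonomy of the weak unstable foliation along a positive multiple of a periodic orbit is contracting. Thus every fixed point of $\sigma$ is attracting. This is impossible for a homeomorphism of $[0,1]$ fixing both endpoints.

The second union is treated by reversing the flow.
\end{proof}

By Lemma~\ref{lem:dense}, each point of $S$ has a small polygonal neighborhood with sides in $\bigcup L^s_n$ and $\bigcup L^u_n$. It is a foliated rectangle at a regular point, and a standard $2k$-gon at a $k$-prong. For large $n$, both $L^s_n$ and $L^u_n$ go up every cusp and cut a neighborhood of it into rectangles. Finitely many of our polygons cover the rest of $S$. It follows that $(L^s_a,L^u_b)$ is a grid for all large $a$ and $b$.

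Fix a large $n$. The points where the adjustment is not smooth are periodic, so they lie in cells of $(L^s_{n+1},L^u_{n+1})$. Smooth it inside these cells. By Remark~\ref{rmk:adjust}, this changes neither $(L^s_n,L^u_n)$ nor $(L^s_{n+1},L^u_n)$. This proves (1). \qed

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Lemma~\ref{lem:binding}(2), $\chi(S)=0$, so no grid on $S$ has a singular cell. Propositions~\ref{prop:tight} and~\ref{prop:spread} give a smooth adjustment inducing a pseudo-Anosov flow, with no singular orbit crossing $S$. The last assertion follows from Lemma~\ref{lem:expansive}.
\end{proof}

\subsection*{Filled blocks}
We now deduce the gluing theorem of \cite{Pau}. By \cite[Proposition~2.17]{Pau}, a filled block with a strongly quasi-transverse gluing map is strongly isotopic to a normalized triple with the same two properties. This triple is a building block with a gluing map in our sense (Remark~\ref{rmk:blocks}), and its sectors are half-planes glued in pairs. The components of $S\ssm L^s$ and of $S\ssm L^u$ are strips, so there is no Reeb region and both laminations go up every cusp. The cells are rectangles by strong quasi-transversality.

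It remains to check that every half-leaf of one lamination meets the other. By \cite[Section~1.2]{Pau}, a half-leaf accumulates on a boundary orbit or on a closed leaf. In the first case it goes up a cusp and meets the other lamination. In the second, the closed leaf belongs to a nonsingular foliation of the boundary. It is therefore not contractible, and cannot lie in a strip. So it crosses the other lamination, and so does the half-leaf.

Corollary~\ref{cor:C} now gives an Anosov flow. A smooth adjustment is a strong isotopy, since it fixes the gluing map near the exit lamination and the boundary orbits.

\subsection*{Blocks with finitely many orbits}
\begin{proof}[Proof of Corollary~\ref{cor:D}]
The laminations are the traces of finitely many separatrices, so they are multicurves. No complementary region of either is a disc, so all the curves are essential. Isotope the gluing map to put the two multicurves in minimal position. There is then no bigon. Since they fill, the complementary regions are discs and every curve meets the other multicurve. So $(L^s,L^u)$ is a grid. A Reeb region has Euler characteristic zero, so there is none, and Theorem~\ref{thm:A} applies.
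\end{proof}

For example, let $\Sigma$ be a closed orientable surface of genus at least two, with two disjoint, nonparallel essential curves. Attach a round $1$-handle to $\Sigma\times[0,1]$ along these curves in $\Sigma\times\{1\}$. This gives a block whose maximal invariant set is a single saddle orbit. Every gluing as in Corollary~\ref{cor:D} yields a pseudo-Anosov flow transverse to $\Sigma$, in which exactly one orbit misses $\Sigma$.

\begin{thebibliography}{BBY}

\bibitem[BF]{BF} T.~Barbot and S.~Fenley, \emph{Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. \textbf{17} (2013), 1877--1954.

\bibitem[BM]{BM} T.~Barthelm\'e and K.~Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem[BP]{BP} T.~Barthelm\'e and N.~Paulet, \emph{Uniqueness of gluings and virtual finiteness of pseudo-Anosov flows on graph manifolds}, arXiv:2608.13526.

\bibitem[BBY]{BBY} F.~B\'eguin, C.~Bonatti and B.~Yu, \emph{Building Anosov flows on 3-manifolds}, Geom. Topol. \textbf{21} (2017), 1837--1930. Section numbers refer to arXiv:1408.3951.

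\bibitem[BL]{BL} C.~Bonatti and R.~Langevin, \emph{Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension}, Ergodic Theory Dynam. Systems \textbf{14} (1994), 633--643.

\bibitem[CCF]{CCF} J.~Cantwell, L.~Conlon and S.~Fenley, \emph{Endperiodic automorphisms of surfaces and foliations}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 66--212.

\bibitem[Do]{Do} C.~I. Doering, \emph{Persistently transitive vector fields on three-dimensional manifolds}, in Dynamical systems and bifurcation theory, Pitman Res. Notes Math. Ser. \textbf{160} (1987), 59--89.

\bibitem[FW]{FW} J.~Franks and R.~Williams, \emph{Anomalous Anosov flows}, Lecture Notes in Math. \textbf{819}, Springer, 1980, 158--174.

\bibitem[Ho]{Ho} S.~Hozoori, \emph{Bi-contact plugs and dynamical hyperbolicity}, arXiv:2610.11243.

\bibitem[IM]{IM} T.~Inaba and S.~Matsumoto, \emph{Nonsingular expansive flows on 3-manifolds and foliations with circle prong singularities}, Japan. J. Math. \textbf{16} (1990), 329--340.

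\bibitem[LT]{LT} M.~Landry and C.~C. Tsang, \emph{Endperiodic maps, splitting sequences, and branched surfaces}, arXiv:2304.14481.

\bibitem[Mo]{Mo} L.~Mosher, \emph{Laminations and flows transverse to finite depth foliations}, preprint, 1996.

\bibitem[Pat]{Pat} M.~Paternain, \emph{Expansive flows and the fundamental group}, Bol. Soc. Brasil. Mat. \textbf{24} (1993), 179--199.

\bibitem[Pau]{Pau} N.~Paulet, \emph{Anosov flows in dimension 3 from gluing building blocks with quasi-transverse boundary}, arXiv:2312.13054.

\bibitem[PS]{PS} T.~Pinsky and F.~Salmoiraghi, \emph{New Anosov flows via bicontact structures}, arXiv:2603.22250.

\bibitem[SS]{SS} R.~J. Sacker and G.~R. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems, I and II}, J. Differential Equations \textbf{15} (1974), 429--458, and \textbf{22} (1976), 478--496.

\end{thebibliography}

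\end{document}
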